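\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\renewcommand{\theenumi}{\alph{enumi}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Inverse spectral theory for monotone potentials]{Inverse spectral theory and exact sum rules for monotone quasiperiodic potentials and the Kohmoto model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider discrete Schr\"odinger operators whose potential samples a bounded monotone function along an irrational rotation. For sampling functions of sawtooth type, we prove that the integrated density of states determines the sampling function, through an explicit formula. For every monotone sampling function, the Lebesgue measure of the spectrum equals the continuous part of its variation. In the Kohmoto model with coupling constant $V>0$, the gaps of negative index have total length $\sqrt{V^2+4}$, and they determine the potential by the same formula. All results hold for every irrational frequency and every coupling strength.
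\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{sec:intro}

Fix an irrational $\alpha\in(0,1)$ and a $1$-periodic function $f:\R\to\R$. For $\theta\in\R$, let $H_\theta$ be the operator on $\ell^2(\Z)$ given by
\begin{equation}\label{eq:H}
(H_\theta\psi)(n):=\psi(n+1)+\psi(n-1)+f(\theta+n\alpha)\psi(n).
\end{equation}
We call $\alpha$ the \emph{frequency} and $f$ the \emph{sampling function}. Throughout, $f$ is \emph{monotone}, by which we mean bounded, right-continuous, and non-decreasing and non-constant on $[0,1)$. Thus $f$ jumps down at each integer, from $b:=f(1-)$ to $a:=f(0)$. If there are no other discontinuities, we say that $f$ has a \emph{single jump}.

Two families are of particular interest. The choice $f=V\chi_{[1-\alpha,1)}$ with $V>0$ gives the Sturmian Hamiltonians, that is, the \emph{Kohmoto model} at irrational frequency. Following \cite{KPS}, we say that $f$ is of \emph{sawtooth type} if it has a single jump and there is a $\gamma>0$ with
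\begin{equation}\label{eq:gamma}
f(y)-f(x)\geq\gamma(y-x),\qquad 0\leq x<y<1.
\end{equation}

Some notation is required for the statements. The spectrum $\Sigma$ of $H_\theta$ does not depend on $\theta$. Let $\mu_\theta$ be the spectral measure of $H_\theta$ and $\delta_0$. The \emph{integrated density of states} is
\[
N(E)=N_{f,\alpha}(E):=\int_0^1\mu_\theta\big((-\infty,E]\big)\,d\theta .
\]
For $k\in\Z\setminus\{0\}$, the \emph{gap of index $k$} is the (a priori possibly empty) open interval
\[
\Gamma_k:=\{E\in\R\setminus\Sigma\,:\,N(E)=k\alpha \bmod 1\}.
\]
Let $H^\pm$ be the restriction of $H_0$ to the sites $\pm n\geq1$, and let $\rho_\pm$ be the spectral measure of $H^\pm$ and $\delta_{\pm1}$. The values $f(n\alpha)$, $n\geq1$, are the diagonal recursion coefficients of the orthonormal polynomials of $\rho_+$. Hence $\rho_+$ and $\alpha$ determine $f$. Finally, for a bounded Borel set $S\subseteq\R$, let $|S|$ be its Lebesgue measure and put
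\[
C_S(z):=\int_S\frac{dE}{E-z}.
\]
The main theorem recovers the operator from its spectrum and the indices of its gaps.

\begin{thm}\label{thm:inverse}
Let $f$ be of sawtooth type and $\alpha\in(0,1)$ be irrational.
\begin{enumerate}
\item For each $k\neq0$, the function $C_\Sigma$ has exactly one zero $\lambda_k$ in $\Gamma_k$, and
\[
\rho_+=\sum_{k\geq1}\frac{|\Sigma|}{C_\Sigma'(\lambda_k)}\,\delta_{\lambda_k},\qquad
\rho_-=\sum_{k\leq-1}\frac{|\Sigma|}{C_\Sigma'(\lambda_k)}\,\delta_{\lambda_k}.
\]
\item Let $g$ be monotone with a single jump and $\alpha'\in(0,1)$ be irrational. If $N_{g,\alpha'}=N_{f,\alpha}$, then $g=f$ and $\alpha'\in\{\alpha,1-\alpha\}$.
\end{enumerate}
\end{thm}

The ambiguity in the frequency is unavoidable, since $n\mapsto-n$ exchanges $\alpha$ and $1-\alpha$. The first step towards Theorem~\ref{thm:inverse} is an exact formula for the size of the spectrum. Let $df_c$ be the non-atomic part of the Stieltjes measure of $f$, and let $\Var_c(f)$ be its mass on one period.

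\begin{thm}\label{thm:measure}
For every monotone $f$ and every irrational $\alpha$, the measure $\int_0^1\mu_\theta\,df_c(\theta)$ is the restriction of Lebesgue measure to $\Sigma$. In particular,
\[
|\Sigma|=\Var_c(f).
\]
\end{thm}

For example, the sawtooth $f(\theta)=V(\theta\bmod1)$ has $|\Sigma|=V$ and $N(E)=V^{-1}|\Sigma\cap(-\infty,E]|$ at all irrational frequencies. In the Kohmoto model $\Sigma$ is a null set. Its role is then taken by the gaps of negative index.

\begin{thm}\label{thm:kohmoto}
Let $f=V\chi_{[1-\alpha,1)}$ with $V>0$ and $\alpha\in(0,1)$ irrational. Put $S:=\bigcup_{k\geq1}\Gamma_{-k}$. Then
\[
|S|=\sum_{k\geq1}|\Gamma_{-k}|=\sqrt{V^2+4}\qquad\text{and}\qquad\frac1{|S|}\int_SE\,dE=\frac V2 .
\]
Moreover, for each $k\geq1$, the function $C_S$ has exactly one zero $\lambda_k$ in $\Gamma_k$, and
\[
\rho_+=\sum_{k\geq1}\frac{|S|}{C_S'(\lambda_k)}\,\delta_{\lambda_k}.
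\]
\end{thm}

So every irrational horizontal section of the Kohmoto butterfly obeys the same two sum rules. The theorem also shows that $H^+$ has a basis of eigenvectors, although Sturmian Hamiltonians on $\Z$ have no eigenvalues \cite{DKL}.

Our starting point is the work of Band, Beckus and Loewy. They determined the order and nesting of the spectral bands of the Kohmoto model for all couplings \cite{BBL1}, and deduced that no $\Gamma_k$ is empty \cite{BBL2}. Theorem~\ref{thm:kohmoto} adds exact metric information to this combinatorial picture. For sampling functions satisfying \eqref{eq:gamma}, Jitomirskaya and Kachkovskiy \cite{JK} initiated the study of localization at all couplings. Kachkovskiy, Parnovski and Shterenberg \cite{KPS} proved Cantor spectrum for sawtooth type and Diophantine frequencies. Recently, Jitomirskaya and Stoiber \cite{JS} obtained Cantor spectrum at all irrational frequencies for a large class containing the sawtooth. Theorem~\ref{thm:measure} is a counterpart, for an infinite-dimensional family, of the Aubry--Andr\'e formula for the measure of the almost Mathieu spectrum; see \cite{AK} and the references there. Its conclusion $|\Sigma|=0$ is due to \cite{BIST} for the Kohmoto model and to \cite{DL} for many other step functions.

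Inverse spectral theory is well developed for periodic and reflectionless operators \cite{Te,SY,DGL}. There the spectrum leaves free one Dirichlet eigenvalue and one sign in each gap, and the methods rest on absolutely continuous spectrum. At large coupling, Craig \cite{Cr} and P\"oschel \cite{Po} constructed potentials with prescribed point spectrum by KAM methods. We are not aware of an earlier non-perturbative reconstruction theorem for an infinite-dimensional class of quasiperiodic operators with singular spectrum. In Theorem~\ref{thm:inverse} the Dirichlet data are forced: the eigenvalue is the zero of $C_\Sigma$, and the sign is that of $k$.

Neither localization nor a trace map is available in the generality of Theorems~\ref{thm:inverse} and~\ref{thm:measure}. We proceed instead by
\begin{itemize}
\item balancing the spectral flow along the loop $\theta\in[0,1]$, see Section~\ref{sec:averaging}. This combines the Birman--Solomyak formula \cite{BS} with the monotone eigenvalue curves and rank one jumps used in \cite{JK}.
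\item showing that the operator nearly decouples, for most energies, along the returns of the rotation to a short interval, see Section~\ref{sec:upper}.
\item bounding the variation of the Green function in $\theta$ by the harmonic measure of $\Sigma$, see Section~\ref{sec:nomass}. The use of a density condition to exclude singular mass is modelled on \cite{PR}.
\item constructing a monotone invariant graph for each index, see Section~\ref{sec:graphs}. The construction is in the spirit of Aubry--Mather theory, and hyperbolicity follows from a version of Denjoy's argument.
\end{itemize}

Section~\ref{sec:weyl} introduces the Weyl functions and collects standard facts. In Section~\ref{sec:main} we derive the three theorems from four propositions, which are then proven in Sections~\ref{sec:averaging}--\ref{sec:graphs}. A convergence lemma for Herglotz functions is left to Appendix~\ref{app:conv}.

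\section{The Weyl functions at the jump}\label{sec:weyl}

Let $H_{\theta-}$ be the operator with potential $n\mapsto f((\theta+n\alpha)-)$. The potential of each of the operators $H_\theta$, $H_{\theta-}$ is a pointwise limit of translates of any other one, and the translations may be chosen to tend to $+\infty$ or to $-\infty$. So all these operators have spectrum $\Sigma$. We use the following well-known facts; see \cite{DF,Te} unless indicated otherwise.
\begin{itemize}
\item $N$ is continuous and $\Sigma$ is the support of $dN$.
\item (Gap labelling \cite{BBG}.) If all discontinuities of $f$ lie in $\Z+\alpha\Z$, then $f$ defines a continuous function on the Sturmian subshift of frequency $\alpha$, and every bounded gap of $\Sigma$ is one of the $\Gamma_k$.
\item (Combes--Thomas.) For $z\in\C_+:=\{\im z>0\}$, the resolvent of a Schr\"odinger operator on a subset of $\Z$ decays exponentially off the diagonal, with constants depending only on $\im z$.
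\item (Denjoy--Koksma \cite{He}.) Let $h$ be $1$-periodic with total variation $\Var(h)$ on the circle. Let $q$ be a \emph{denominator} of $\alpha$, that is, the denominator of a continued fraction convergent. Then for all $\theta$,
\begin{equation}\label{eq:DK}
\Big|\sum_{n=1}^qh(\theta+n\alpha)-q\int_0^1h\Big|\leq\Var(h).
\end{equation}
\item (Chain rule \cite[Thm.~3.96]{AFP}.) If $h=(h_1,\dots,h_d)$ is locally of bounded variation and $\Phi$ is $C^1$, then the non-atomic part of $d(\Phi\circ h)$ is $\sum_j\partial_j\Phi(h)\,(dh_j)_c$.
\end{itemize}

For $z\in\C_+$, put $G_\theta(z):=\langle\delta_0,(H_\theta-z)^{-1}\delta_0\rangle$, define $G_{\theta-}$ likewise, and let
\[
m_\pm(z):=\int\frac{d\rho_\pm(E)}{E-z},\qquad F(z):=z+m_+(z)+m_-(z).
\]
Let $H(t)$ be obtained from $H_0$ by changing the potential at the origin to $t$. Its Green function at the origin is $(t-F)^{-1}$. We have $H_0=H(a)$, and $H_{0-}=H(b)$ if $f$ has a single jump.

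The functions $m_\pm$ are meromorphic on $\C\setminus\Sigma$. \emph{They have no common pole there}, since eigenvectors of $H^+$ and $H^-$ with the same eigenvalue can be glued to an eigenvector of $H_0$ vanishing at the origin.

The next lemma is the usual exponential representation behind trace formulas; compare \cite{GS}.

\begin{lem}\label{lem:exp}
Let $M(z)=z+\int\frac{d\rho(E)}{E-z}$, where $\rho$ is a finite positive measure of compact support, and let $s<t$. There is a compactly supported $\xi:\R\to[0,1]$ with
\[
\log\frac{M(z)-t}{M(z)-s}=\int_s^t\frac{dy}{y-M(z)}=\int\frac{\xi(E)\,dE}{E-z},\qquad z\in\C_+ .
\]
It satisfies $\int\xi\,dE=t-s$ and $\int E\xi\,dE=\frac12(t^2-s^2)$. Almost everywhere, $\xi(E)=1$ if $M(E+i0)\in(s,t)$, and $\xi(E)=0$ if $M(E+i0)\in\R\setminus[s,t]$.
\end{lem}

\begin{proof}
The function on the left has imaginary part in $(0,\pi)$, and it is analytic and vanishes at infinity. Hence it has the stated representation, where $\pi\xi$ is the boundary value of its imaginary part. The moments are read off from $M(z)=z+O(1/z)$.
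\end{proof}

\section{Proofs of the main theorems and some consequences}\label{sec:main}

The proofs rest on the following four propositions, which we assume in this section. Write
\[
\nu:=\int_0^1\mu_\theta\,df_c(\theta).
\]

\begin{prop}[Spectral averaging]\label{prop:averaging}
The measure $\nu$ is dominated by Lebesgue measure. If $f$ has a single jump, then $\int\frac{d\nu(E)}{E-z}=\log\frac{F(z)-b}{F(z)-a}$ on $\C_+$.
\end{prop}

\begin{prop}[Upper bound]\label{prop:upper}
The measures $\rho_\pm$ are singular, and $|\Sigma|\leq\Var_c(f)$.
\end{prop}

\begin{prop}[No mass on the spectrum]\label{prop:nomass}\leavevmode
\begin{enumerate}
\item If $f$ is of sawtooth type, then for all $E\in\Sigma$ and all denominators $q$,
\[
\im C_\Sigma\Big(E+\frac{2\pi i}q\Big)\geq\frac{\gamma}{4(\pi+\gamma)}.
\]
\item In the Kohmoto model, $\rho_+(\Sigma)=0$.
\end{enumerate}
\end{prop}

\begin{prop}[Sign rule]\label{prop:sign}
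Let $k\geq1$.
\begin{enumerate}
\item If $f$ takes infinitely many values, then $\Gamma_k$ and $\Gamma_{-k}$ are non-empty.
\item If $f$ has a single jump, then $m_+$ has a pole in $\Gamma_k$ and $m_-$ has a pole in $\Gamma_{-k}$.
\item In the Kohmoto model, $m_+$ has a pole in $\Gamma_k$. Moreover, there is an $s\in[0,V]$ such that $H^-$ has an eigenvalue in $\Gamma_{-k}$ after its potential at the site $-1$ is changed to $s$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
The measure $\nu$ is supported in $\Sigma$ and has mass $\Var_c(f)$. By Proposition~\ref{prop:averaging}, it is dominated by Lebesgue measure on $\Sigma$. By Proposition~\ref{prop:upper}, the latter has mass at most $\Var_c(f)$. So the two measures coincide.
\end{proof}

If $f$ has a single jump, then Theorem~\ref{thm:measure}, Proposition~\ref{prop:averaging} and Lemma~\ref{lem:exp} give the trace formula
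\begin{equation}\label{eq:trace}
\log\frac{F-b}{F-a}=C_\Sigma,\qquad b-a=|\Sigma|,\qquad\frac{a+b}2=\frac1{|\Sigma|}\int_\Sigma E\,dE .
\end{equation}
In particular, the set $\Sigma$ alone determines
\begin{equation}\label{eq:F}
F=a+\frac{|\Sigma|}{1-\exp C_\Sigma}.
\end{equation}
Only the first two propositions have been used so far. Hence Theorem~\ref{thm:measure} and \eqref{eq:trace} are at our disposal in the proof of Proposition~\ref{prop:nomass}.

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
(a) The measure $\rho:=\rho_++\rho_-$ is singular. Therefore $|F(E+i\varepsilon)|\to\infty$ as $\varepsilon\downarrow0$ for $\rho$-almost every $E$. At such a point, $C_\Sigma(E+i\varepsilon)\to0$ by \eqref{eq:trace}. Proposition~\ref{prop:nomass}(a) rules this out on $\Sigma$, so $\rho(\Sigma)=0$.

By \eqref{eq:F}, the poles of $F$ in $\R\setminus\Sigma$ are the zeros $\lambda$ of $C_\Sigma$, and $\rho(\{\lambda\})=|\Sigma|/C'_\Sigma(\lambda)$. The function $C_\Sigma$ is strictly increasing on each gap and has no zero in the two unbounded ones. Each bounded gap is some $\Gamma_k$. By Proposition~\ref{prop:sign}(b), $\Gamma_k$ contains a pole of $m_+$ if $k>0$, and of $m_-$ if $k<0$. This pole is then the only pole of $F$ in $\Gamma_k$, and it is not shared by $m_+$ and $m_-$. This proves (a).

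(b) The two operators have the same spectrum, since it is the support of $dN$. By gap labelling and Proposition~\ref{prop:sign}(a), the values of $N$ on the bounded gaps form the set $(\Z+\alpha\Z)\cap(0,1)$, and also the set $(\Z+\alpha'\Z)\cap(0,1)$. Thus $\alpha'\in\{\alpha,1-\alpha\}$. As $N_{g,1-\alpha}=N_{g,\alpha}$, we may assume $\alpha'=\alpha$. Then $f$ and $g$ have the same gaps $\Gamma_k$. By \eqref{eq:trace} and \eqref{eq:F} they have the same $F$, hence the same $\rho$, and $\rho(\Sigma)=0$ by (a). The second paragraph of the proof of (a) applies to $g$ as well. So $f$ and $g$ have the same $\rho_+$. It follows that $f(n\alpha)=g(n\alpha)$ for all $n\geq1$, and $f=g$ by right-continuity.
\end{proof}

\begin{rem*}
Condition \eqref{eq:gamma} enters only through Proposition~\ref{prop:nomass}(a). We do not know whether Theorem~\ref{thm:inverse} remains true without it.
\end{rem*}

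\begin{proof}[Proof of Theorem~\ref{thm:kohmoto}]
The potential $v$ of $H_0$ satisfies $v(-1)=V$, $v(0)=0$ and $v(-1-n)=v(n)$ for $n\geq1$. Put $M(z):=z+m_+(z)$. By this symmetry, the compression of $(H_0-z)^{-1}$ to the sites $-1,0$ is the inverse of
\[
\begin{pmatrix}V-M(z)&1\\1&-M(z)\end{pmatrix}.
\]
The determinant is $(M-y_+)(M-y_-)$, where $y_\pm:=\frac12\big(V\pm\sqrt{V^2+4}\big)$. Hence $M$ omits the values $y_\pm$ on $\R\setminus\Sigma$. So $M$ maps each gap either into $(y_-,y_+)$ or into the complementary open arc of $\R\cup\{\infty\}$.

The second case occurs for the unbounded gaps. By Proposition~\ref{prop:sign}(c), it also occurs for $\Gamma_k$ with $k\geq1$. The modified operator in Proposition~\ref{prop:sign}(c) has Weyl function $(s-M)^{-1}$. So $M$ takes the value $s\in[0,V]\subseteq(y_-,y_+)$ in $\Gamma_{-k}$, and the first case occurs there. This accounts for all gaps, and $|\Sigma|=0$ by Theorem~\ref{thm:measure}. Lemma~\ref{lem:exp} now gives
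\[
\log\frac{M-y_+}{M-y_-}=C_S,
\]
together with the two sum rules.

Thus $M=y_-+|S|/(1-\exp C_S)$. It has no pole in $S$. In the remaining gaps its poles are the zeros of $C_S$, which is strictly increasing on each of them and has no zero in the unbounded ones. So there is exactly one pole $\lambda_k$ in each $\Gamma_k$, $k\geq1$, and $\rho_+(\{\lambda_k\})=|S|/C_S'(\lambda_k)$. By Proposition~\ref{prop:nomass}(b), $\rho_+$ has no other mass.
\end{proof}

We close this section with two consequences. The first extends the Cantor spectrum results of \cite{KPS,JS} to all bounded monotone functions.

\begin{cor}
For every monotone $f$ and every irrational $\alpha$, the spectrum $\Sigma$ is a Cantor set.
\end{cor}

\begin{proof}
There are no isolated points, since $N$ is continuous. If $f$ takes finitely many values, then $|\Sigma|=0$ by Theorem~\ref{thm:measure}. Otherwise, the values of $N$ on the gaps are dense in $[0,1]$ by Proposition~\ref{prop:sign}(a). Then $N$ is not strictly increasing on any interval, so $\Sigma$ contains no interval.
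\end{proof}

The second makes precise the gap filling found in \cite[Thm.~1.2]{KPS}. A single impurity produces pure point spectrum, with no arithmetic condition on $\alpha$.

\begin{cor}
Let $f$ be of sawtooth type and $t\in\R\setminus[a,b]$. Then $H(t)$ has a basis of eigenvectors. It has exactly one eigenvalue in each $\Gamma_k$, one outside the convex hull of $\Sigma$, and no others.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:inverse}, $\rho_+$ and $\rho_-$ are mutually singular. So $\delta_1+\delta_{-1}$ is cyclic for $H^+\oplus H^-$, and $\delta_0$ is cyclic for $H(t)$. Its spectral measure has the transform $(t-F)^{-1}$. Hence it is singular and carried by $\{E:F(E+i0)=t\}$. On this set, $C_\Sigma(E+i0)$ equals the non-zero real number $\log\frac{t-b}{t-a}$. By Proposition~\ref{prop:nomass}(a), the set misses $\Sigma$.

If $E_0$ is an edge of a gap, then $\int_\Sigma|E-E_0|^{-1}dE=\infty$. Otherwise, dominated convergence would give $\im C_\Sigma(E_0+i\varepsilon)\to0$. So $C_\Sigma$ maps each bounded gap bijectively onto $\R$, and the two unbounded gaps onto $(0,\infty)$ and $(-\infty,0)$.
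\end{proof}

\section{Spectral averaging along the circle}\label{sec:averaging}

As $\theta$ increases, the potential increases at every site, except when a site crosses the downward jump. After one period the operator is back where it started. The next lemma expresses this balance.

For $n\neq0$, put $U(n):=f(n\alpha)-f((n\alpha)-)\geq0$. Let $D_n(z)$ be the Green function at the site $n$ of the restriction of $H_{0-}$ to $\Z\setminus\{0\}$. Arguments are taken in $(-\pi,\pi)$.

\begin{lem}\label{lem:pump}
For $z\in\C_+$ and $n\neq0$,
\[
\int_0^1\im G_\theta(z)\,df_c(\theta)+\arg\big(1+U(n)D_n(z)\big)\leq\arg G_0(z)-\arg G_{0-}(z).
\]
If $f$ has a single jump, then $U(n)=0$ and equality holds.
\end{lem}

\begin{proof}
For a Hermitian matrix $X$ with eigenvalues $\lambda_j(X)$, put $\Phi(X):=\sum_j\arg(\lambda_j(X)-z)$. This is a smooth branch of $\arg\det(X-z)$. It is non-decreasing in $X$ by the min-max principle. Let $R:=(X-z)^{-1}$. Adding $t\geq0$ to the $j$-th diagonal entry of $X$ increases $\Phi$ by $\arg(1+tR(j,j))$. In particular, the corresponding partial derivative of $\Phi$ is $\im R(j,j)$. If $X^\circ$ is $X$ with the site $0$ deleted, then Cramer's rule and interlacing give
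\begin{equation}\label{eq:delete}
\Phi(X)=\Phi(X^\circ)-\arg R(0,0).
\end{equation}

Consider the periodic function $h(\theta):=\Phi(H_\theta|_{[1,L]})$. For $1\leq j\leq L$, let a superscript $j$ indicate that the operators are restricted to $[1-j,L-j]$. By the chain rule and a translation by $j$, the non-atomic part of $dh$ has total mass
\[
\sum_{j=1}^L\int_0^1\im G^j_\theta(z)\,df_c(\theta).
\]
The jumps of $h$ outside the points $-j\alpha$, $1\leq j\leq L$, are non-negative. The jump at $-j\alpha$ equals $\Phi(H^j_0)-\Phi(H^j_{0-})$. Away from the origin, the potential of $H_0$ exceeds that of $H_{0-}$ by $U\geq0$. So by \eqref{eq:delete} this jump is at least
\[
\arg\big(1+U(n)D^j_n(z)\big)-\arg G^j_0(z)+\arg G^j_{0-}(z),
\]
where the first term is omitted if $n\notin[1-j,L-j]$. If $f$ has a single jump, this is an equality and $h$ has no further jumps.

The total mass of $dh$ is zero. All the terms above are uniformly bounded. By strong resolvent convergence, they tend to their infinite-volume versions as $\min\{j,L-j\}\to\infty$. Divide by $L$ and let $L\to\infty$.
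\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:averaging}]
Lemma~\ref{lem:pump} gives $\im\int\frac{d\nu(E)}{E-z}\leq\pi$ on $\C_+$, which is the first claim. If $f$ has a single jump, then $G_0/G_{0-}=(F-b)/(F-a)$. So the two functions in the second claim have the same imaginary part. Both vanish at infinity, hence they are equal.
\end{proof}

\section{Proving the upper bound on the measure of the spectrum}\label{sec:upper}

\subsection{Absence of absolutely continuous spectrum}

The next lemma is in the spirit of \cite{DK}. Lemma~\ref{lem:pump} allows us to include functions with infinitely many jumps on one orbit.

\begin{lem}\label{lem:singular}
The boundary values $m_\pm(E+i0)$ are real for almost every $E$. Equivalently, $\rho_\pm$ are singular.
\end{lem}

\begin{proof}
Suppose that one of $\im m_\pm(E+i0)$ is positive on a set $Z$ with $|Z|>0$. By Remling's theorem \cite[Thm.~1.4]{Re}, every limit $w$ of translates of the corresponding half-line potential is reflectionless on $Z$. This means that its Weyl functions satisfy
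\[
m^w_+(E+i0)+\overline{m^w_-(E+i0)}=w(0)-E\qquad\text{for almost every }E\in Z.
\]
The Green function of $w$ at the origin then has the boundary value $i/(2\im m^w_\pm(E+i0))$. As it is finite almost everywhere, it is purely imaginary and $\im m^w_\pm(E+i0)>0$, for almost every $E\in Z$. All this applies to $H_0$ and to $H_{0-}$.

If $U(n)=0$ for all $n\neq0$, then $1/G_{0-}-1/G_0=b-a$. This is impossible when both terms are purely imaginary. So let $U(n)>0$ for some $n\neq0$. The right hand side in Lemma~\ref{lem:pump} tends to $\frac\pi2-\frac\pi2=0$ almost everywhere on $Z$. On a half-line, the spectral measure of $\delta_n$ is that of the first site multiplied by the square of a non-zero polynomial. Hence $D_n(E+i0)\in\C_+$ almost everywhere on $Z$. So $\arg(1+U(n)D_n)$ has a positive limit there, contradicting Lemma~\ref{lem:pump}.
\end{proof}

\subsection{Decoupling along return times}

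\begin{proof}[Proof of Proposition~\ref{prop:upper}]
In view of Lemma~\ref{lem:singular}, it remains to bound $|\Sigma|$. Fix $\varepsilon,\delta>0$. Choose a finite set $P\subseteq(0,1)$ such that the jumps of $f$ in $(0,1)\setminus P$ add up to less than $\varepsilon$.

\underline{Step 1:} We exclude the energies swept out by the blocks between returns. Let $\eta>0$ be small. The first return map of the rotation to $[0,\eta)$ exchanges at most three half-open intervals, each with a constant return time. Cut them further at the points whose orbit meets $P$ before returning. We get at most $3+\#P$ intervals $B_i=[\theta_i,\theta_i')$ with return times $r_i$. The arcs $B_i+j\alpha$, $0\leq j<r_i$, partition the circle. None of them has a point of $P\cup\{0\}$ in its interior.

Let $X_i$ and $Y_i$ be the restrictions of $H_{\theta_i}$ and $H_{\theta'_i-}$ to $[1,r_i-1]$. Then
\[
X_i\leq H_\theta|_{[1,r_i-1]}\leq Y_i\quad\text{for }\theta\in B_i,\qquad\sum_i\tr(Y_i-X_i)\leq\Var_c(f)+\varepsilon.
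\]
Order the eigenvalues increasingly and put $K_\eta:=\bigcup_{i,j}[\lambda_j(X_i),\lambda_j(Y_i)]$. This is a compact set with $|K_\eta|\leq\Var_c(f)+\varepsilon$.

For a matrix $X$ on $[1,r_i-1]$, let $W_X(z)$ be the $2\times2$ compression of $(X-z)^{-1}$ to the sites $1$ and $r_i-1$. Let $E\notin K_\eta$ and $X_i\leq X\leq Y_i$. The spectrum of $X$ lies in $K_\eta$. The same holds along the line segments from $X_i$ to $X$ and from $X$ to $Y_i$. Differentiating the resolvent along these segments gives
\begin{equation}\label{eq:sandwich}
W_{Y_i}(E)\leq W_X(E)\leq W_{X_i}(E).
\end{equation}

\underline{Step 2:} We let $\eta\to0$. Then all $r_i$ tend to infinity. Both $B_i$ and $B_i+r_i\alpha$ lie in $[0,\eta)$ modulo $1$, and $f$ is right-continuous. So the potentials of $X_i$ and $Y_i$ converge to that of $H^+$ when seen from the left end, and to that of $H^-$ when seen from the right end. By strong resolvent convergence and the Combes--Thomas estimate,
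\[
W_{X_i}(z),\ W_{Y_i}(z)\longrightarrow W(z):=\begin{pmatrix}m_+(z)&0\\0&m_-(z)\end{pmatrix},\qquad z\in\C_+,
\]
for any choice of $i=i(\eta)$. By Lemma~\ref{lem:singular}, $W(E+i0)$ is Hermitian almost everywhere. Lemma~\ref{lem:conv} therefore gives convergence in measure on $\Sigma$. The number of indices $i$ is bounded. So there are sets $Z_\eta$ with $|Z_\eta|\to0$ such that, for $E\in\Sigma\setminus Z_\eta$, all the matrices $W_{X_i}(E)$ and $W_{Y_i}(E)$ are within $\delta$ of the Hermitian matrix $W(E+i0)$.

\underline{Step 3:} Let $E\in\Sigma\setminus(K_\eta\cup Z_\eta)$, where $\eta$ is so small that $f(\eta)-a\leq\delta$. Let $\mathcal R$ be the set of $n\in\Z$ with $n\alpha\bmod1\in[0,\eta)$. On $\ell^2(\Z\setminus\mathcal R)$, the operator $H_0-E$ is a direct sum of blocks $X-E$ as in Step~1, so it is boundedly invertible there.

Its Schur complement on $\ell^2(\mathcal R)$ is multiplication by $f(n\alpha)-E$, minus the sum of the matrices $W_X(E)$. Each of them acts on the two consecutive sites of $\mathcal R$ which enclose the block $X$. By \eqref{eq:sandwich}, each is within $\delta$ of $W(E+i0)$. So the Schur complement differs from the scalar $a-F(E+i0)$ by at most $3\delta$ in norm. It is not invertible, because $E\in\Sigma$. Hence $|a-F(E+i0)|\leq3\delta$.

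Letting $\eta\to0$, we conclude that
\[
|\Sigma|\leq\Var_c(f)+\varepsilon+\big|\{E\in\Sigma:|a-F(E+i0)|\leq3\delta\}\big|.
\]
A non-constant Herglotz function takes the boundary value $a$ only on a null set. It remains to let $\delta,\varepsilon\to0$.
\end{proof}

\section{Proving that the half-line measures avoid the spectrum}\label{sec:nomass}

\subsection{Sampling functions of sawtooth type}

Let $z=E+i\varepsilon\in\C_+$ and put
\[
p(\theta):=\varepsilon\im G_\theta(z)=\Big\langle\delta_0,\frac{\varepsilon^2}{(H_\theta-E)^2+\varepsilon^2}\,\delta_0\Big\rangle .
\]

\begin{lem}\label{lem:var}
If $f$ is of sawtooth type, then
\[
\int_0^1p(\theta)\,d\theta\leq\frac\varepsilon\gamma\im C_\Sigma(z)\qquad\text{and}\qquad\Var(p)\leq2\im C_\Sigma(z).
\]
\end{lem}

\begin{proof}
Theorem~\ref{thm:measure} and \eqref{eq:trace} give
\begin{equation}\label{eq:two}
\int_0^1\im G_\theta(z)\,df_c(\theta)=\int_a^b\im\frac{1}{t-F(z)}\,dt=\im C_\Sigma(z).
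\end{equation}
The first claim follows, since $df_c\geq\gamma\,d\theta$.

Define $p_L$ like $p$, with $H_\theta$ restricted to $[-L,L]$. Then $p_L\to p$ pointwise, so $\Var(p)\leq\liminf\Var(p_L)$. The derivative of a resolvent entry $R(0,0)$ with respect to the potential at $n$ is $-R(0,n)^2$. The only jumps of $p_L$ are at $\theta=-n\alpha$, $|n|\leq L$. There the potential at $n$ changes from $b$ to $a$ and nothing else changes. Apply the chain rule and translate by $n$. With $\Lambda_n:=[-L-n,L-n]$, this yields
\begin{align*}
\Var(p_L)\leq{}&\varepsilon\sum_{|n|\leq L}\int_0^1\big|(H_\theta|_{\Lambda_n}-z)^{-1}(-n,0)\big|^2\,df_c(\theta)\\
&+\varepsilon\sum_{|n|\leq L}\int_a^b\big|(H(t)|_{\Lambda_n}-z)^{-1}(-n,0)\big|^2\,dt .
\end{align*}
By the Combes--Thomas estimate we may let $L\to\infty$ term by term. The resolvent $R$ of a self-adjoint operator at $z$ satisfies $\varepsilon\sum_n|R(n,0)|^2=\im R(0,0)$. So the two sums converge to the two integrals in \eqref{eq:two}.
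\end{proof}

\begin{lem}\label{lem:quasi}
For $E\in\Sigma$ and $q\geq1$, there is a unit vector $\phi$ supported on $q$ consecutive sites with $\|(H_0-E)\phi\|\leq2\pi/q$.
\end{lem}

\begin{proof}
Let $\zeta(n):=\sin\frac{\pi n}{q+1}$ for $1\leq n\leq q$, and $\zeta(n):=0$ otherwise. Put $\zeta_j:=\zeta(\cdot-j)$. Then $\|\zeta_1-\zeta\|\leq\frac\pi{q+1}\|\zeta\|$. For a unit vector $\psi$, we have $\sum_j\|\zeta_j\psi\|^2=\|\zeta\|^2$. Commuting $H_0$ with $\zeta_j$ gives
\[
\Big(\sum_j\|(H_0-E)\zeta_j\psi\|^2\Big)^{1/2}\leq\Big(\|(H_0-E)\psi\|+\frac{2\pi}{q+1}\Big)\|\zeta\| .
\]
Choose $\psi$ so that the bracket on the right is less than $2\pi/q$. Then one of the $\zeta_j\psi$, normalized, has the required property.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nomass}(a)]
Let $\varepsilon=2\pi/q$. Take $\phi$ from Lemma~\ref{lem:quasi}, supported in an interval $\Lambda$ of $q$ sites. The sum $\sum_{n\in\Lambda}p(n\alpha)$ is the trace of the compression of the positive operator $\varepsilon^2((H_0-E)^2+\varepsilon^2)^{-1}$ to $\Lambda$. Testing with $\phi$ and using Jensen's inequality, we get
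\[
\sum_{n\in\Lambda}p(n\alpha)\geq\frac{\varepsilon^2}{\|(H_0-E)\phi\|^2+\varepsilon^2}\geq\frac12 .
\]
By \eqref{eq:DK} and Lemma~\ref{lem:var}, the same sum is at most $\big(\frac{2\pi}\gamma+2\big)\im C_\Sigma(z)$.
\end{proof}

\subsection{The Kohmoto model}

Here and in Section~\ref{sec:graphs} we use the transfer matrices
\[
A_v:=\begin{pmatrix}E-v&-1\\1&0\end{pmatrix}.
\]
If the potential at $n$ equals $v$, then $A_v$ maps $(\psi(n),\psi(n-1))^t$ to $(\psi(n+1),\psi(n))^t$ for every solution $\psi$ at energy $E$.

We recall three known results. First, let $c_1,c_2,\dots$ be the continued fraction digits of $\alpha$. Define words by $s_0=0$, $s_1=0^{c_1-1}V$ and $s_{n+1}=s_n^{c_{n+1}}s_{n-1}$. For $n\geq1$, the potential of $H^+$ begins with $s_n$, and the words $s_{n+1}s_n$ and $s_ns_{n+1}$ differ only by exchanging their last two letters, which are distinct \cite[Ch.~2]{Lo}. Second, for $E\in\Sigma$, the traces of the transfer matrices over the words $s_n$ are bounded in $n$ \cite{BIST}.

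Third, let $\psi_y$ be the solution with $(\psi(1),\psi(0))^t=y$. Put $e:=(1,0)^t$ and $\|\psi\|_L^2:=\sum_{n=1}^L|\psi(n)|^2$. The singular part of $\rho_+$ is carried by the energies at which $\psi_e$ is \emph{subordinate}, meaning that $\|\psi_e\|_L/\|\psi_y\|_L\to0$ for all $y$ not parallel to $e$ \cite{JL}.

\begin{proof}[Proof of Proposition~\ref{prop:nomass}(b)]
Since $\rho_+$ is singular, it suffices to show that $\psi_e$ is not subordinate for any $E\in\Sigma$. Let $n$ be large, $X:=s_{n+1}$ and $Y:=s_n$. Let $w$ be $X$ without its last two letters. Thus $Yw$ is $XY$ without its last two letters. The potential begins with $XYX$ or with $XXY$, so it begins with $XYw$. Let $L$ be the length of this word.

The word $w$ occurs in it after each of the prefixes $\emptyset$, $Y$, $X$ and $XY$, and these four copies cover $[1,L]$. Let $A$ and $B$ be the transfer matrices over $X$ and $Y$. Let $\|y\|_w$ be the $\ell^2$-norm of $\psi_y$ on the first copy of $w$. Then
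\begin{equation}\label{eq:four}
\|\psi_y\|_L^2\leq\sum_{T\in\{1,A,B,BA\}}\|Ty\|_w^2\leq4\|\psi_y\|_L^2 .
\end{equation}

The commutator $BAB^{-1}A^{-1}$ equals $K$ or $K^{-1}$, where $K:=A_0A_V(A_VA_0)^{-1}$ does not depend on $n$. The traces $t_1:=\tr A$ and $t_2:=\tr B$ are bounded in $n$. So is $t_3:=\tr BA$, by the Fricke identity $\tr K=t_1^2+t_2^2+t_3^2-t_1t_2t_3-2$. We also have
\[
A^2=t_1A-1,\qquad B^2=t_2B-1,\qquad AB+BA=t_2A+t_1B+(t_3-t_1t_2).
\]
Hence any fixed word in $A^{\pm1},B^{\pm1}$ is a linear combination of $1,A,B,BA$ whose coefficients are fixed polynomials in $t_1,t_2,t_3$. Apply this to the four matrices $TK$. Then \eqref{eq:four} gives $\|\psi_{Ke}\|_L\leq C\|\psi_e\|_L$ with $C$ independent of $n$. The vector $Ke=(1+EV,V)^t$ is not parallel to $e$. So $\psi_e$ is not subordinate.
\end{proof}

\section{Monotone invariant graphs and the sign rule}\label{sec:graphs}

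\subsection{Pr\"ufer angles}

Put $e(x):=(\cos\pi x,\sin\pi x)^t$. For fixed $E$, let $T_v$ be the increasing diffeomorphism of $\R$ determined by $A_ve(x)=\|A_ve(x)\|\,e(T_v(x))$ and $T_v(-\frac12)=0$. For all $v\in\R$ and $j\in\Z$,
\begin{gather}
T_v(x+1)=T_v(x)+1,\qquad T_v(j-\tfrac12)=j,\label{eq:T1}\\
T_v'(x)=\|A_ve(x)\|^{-2},\qquad\partial_vT_v(x)=\tfrac1\pi\sin^2(\pi T_v(x)).\label{eq:T2}
\end{gather}
So $T_v(x)$ is strictly increasing in $v$ unless it is an integer, in which case it does not depend on $v$.

A sequence with $x_n=T_{f(\theta+n\alpha)}(x_{n-1})$ corresponds to a solution $\psi$ with $(\psi(n+1),\psi(n))^t$ parallel to $e(x_n)$. In particular, $\psi(n)=0$ if and only if $x_n\in\Z$. We use two consequences of Sturm oscillation theory \cite[Ch.~4]{Te}. First, $x_n/n\to1-N(E)$. Second, for any potential on $[1,q-1]$, if $E$ is the $i$-th largest eigenvalue of the corresponding matrix and $x_0=0$, then $x_q=i$.

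\subsection{Existence of the graphs}

Fix $k\geq1$ and put $l:=\lfloor k\alpha\rfloor$.

\begin{lem}\label{lem:graph}
There are $E\in\R$ and a non-decreasing, right-continuous $u:\R\to\R$ such that $u(\theta+1)=u(\theta)+k$, $u(0-)\leq0\leq u(0)$ and
\begin{equation}\label{eq:inv}
u(\theta)=T_{f(\theta)}\big(u(\theta-\alpha)\big)+l\qquad\text{for all }\theta\in\R.
\end{equation}
\end{lem}

\begin{proof}
Let $\frac pq$ be a convergent of $\alpha$ with $q>k$ and $\lfloor kp/q\rfloor=l$. Then $i:=kp-lq$ lies in $\{1,\dots,q-1\}$. Let $E_q$ be the $i$-th largest eigenvalue for the potential $f(np/q)$ on $[1,q-1]$. At this energy, the Pr\"ufer angles of the periodic potential $f(np/q)$ with $x_0=0$ satisfy $x_{n+q}=x_n+i$. Therefore
\[
u_q(np/q+j):=x_n+nl+jk,\qquad n,j\in\Z,
\]
is well defined on $\frac1q\Z$. It satisfies $u_q(0)=0$, $u_q(\theta+1)=u_q(\theta)+k$, and \eqref{eq:inv} with $\frac pq$ in place of $\alpha$.

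We claim that the periodic function $d(\theta):=u_q(\theta+\frac1q)-u_q(\theta)$ is positive. For $\theta\in\frac1q\Z$,
\[
u_q(\theta+\tfrac1q)\geq T_{f(\theta)}\big(u_q(\theta+\tfrac1q-\tfrac pq)\big)+l .
\]
Indeed, if $\theta+\frac1q\notin\Z$, this follows from $f(\theta+\frac1q)\geq f(\theta)$. If $\theta+\frac1q\in\Z$, then the left hand side is an integer, so the value of the potential is irrelevant and equality holds. Consequently, $d(\theta-\frac pq)>0$ implies $d(\theta)>0$. The sum of $d$ over a period is $k$, so $d$ is positive somewhere. Since $p$ and $q$ are coprime, it is positive everywhere.

Extend $u_q$ to $\R$ by $u_q(\theta):=u_q(\lfloor q\theta\rfloor/q)$. The energies $E_q$ are bounded. By Helly's theorem, $E_q\to E$ and $u_q\to\tilde u$ pointwise along a subsequence, where $\tilde u$ is non-decreasing and $\tilde u(0)=0$. Equation \eqref{eq:inv} holds for $\tilde u$ whenever $f$ is continuous at $\theta$ and $\tilde u$ is continuous at $\theta-\alpha$. So it holds everywhere for $u(\theta):=\tilde u(\theta+)$.
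\end{proof}

\subsection{Hyperbolicity of the graphs}

With $E$ and $u$ as in Lemma~\ref{lem:graph}, define
\[
\varphi(\theta):=\log T'_{f(\theta)}\big(u(\theta-\alpha)\big),\qquad\Pi_n(\theta):=\exp\sum_{j=1}^n\varphi(\theta+j\alpha).
\]
The function $\varphi$ is $1$-periodic and of bounded variation.

\begin{lem}\label{lem:denjoy}
If $f$ takes infinitely many values, or if two of its discontinuities differ by $\alpha$, then $\int_0^1\varphi<0$.
\end{lem}

\begin{proof}
Assume that $\int_0^1\varphi\geq0$. By \eqref{eq:DK}, every denominator $q$ satisfies
\begin{equation}\label{eq:lower}
\Pi_q\geq e^{-\Var(\varphi)}\quad\text{on }\R.
\end{equation}

\underline{Step 1:} We show that $u$ is continuous. Put $\Delta(\theta):=u(\theta)-u(\theta-)$. Equation \eqref{eq:inv} also holds for the left limits. Let $C$ be a Lipschitz constant for all $\log T_v'$ with $v\in[a,b]$. If $\theta\notin\Z$, then $f(\theta-)\leq f(\theta)$, and so
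\begin{equation}\label{eq:jump}
\Delta(\theta)\geq e^{\varphi(\theta)-C\Delta(\theta-\alpha)}\Delta(\theta-\alpha).
\end{equation}
If $\Delta(0)=0$, then $u(0)=u(0-)=0$, and \eqref{eq:T1} gives $\Delta(-\alpha)=0$. Thus in all cases a jump at $\theta-\alpha$ forces a jump at $\theta$.

So if $u$ has a jump, it has one at a point $\theta$ with $\theta+n\alpha\notin\Z$ for all $n\geq1$. We have $\sum_n\Delta(\theta+n\alpha)\leq k$. But \eqref{eq:jump} and \eqref{eq:lower} give $\Delta(\theta+q\alpha)\geq e^{-\Var(\varphi)-Ck}\Delta(\theta)$ for all denominators $q$. This is a contradiction.

\underline{Step 2:} As $u$ is continuous, the chain rule and \eqref{eq:T2} give
\begin{equation}\label{eq:du}
du(\theta)=e^{\varphi(\theta)}du(\theta-\alpha)+d\sigma(\theta),\qquad d\sigma:=\tfrac1\pi\sin^2(\pi u)\,df_c .
\end{equation}
Integrating $\Pi_n$ over a period yields $\int\Pi_n\,du=\int\Pi_{n+1}\,du+\int\Pi_n\,d\sigma$. Hence $\sum_n\int\Pi_n\,d\sigma\leq k$, and \eqref{eq:lower} forces $\sigma=0$. Now \eqref{eq:du} shows that the support of $du$ is invariant under the rotation. So $u$ is strictly increasing, and $Z:=u^{-1}(\Z)$ has $k$ points in each period.

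Since $\sigma=0$, the non-atomic measure $df_c$ is supported in $Z$, so it vanishes. At a discontinuity $\theta$ of $f$, the maps $T_{f(\theta)}$ and $T_{f(\theta-)}$ agree at $u(\theta-\alpha)$, because $u$ is continuous. This means $\theta\in Z$. So $f$ takes at most $k$ values. Finally, by \eqref{eq:T1} and \eqref{eq:inv}, the points $\theta$ and $\theta-\alpha$ cannot both lie in $Z$. This contradicts the assumption on $f$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sign}]
Suppose that $f$ and $\alpha$ satisfy the assumption of Lemma~\ref{lem:denjoy}. For every $\theta$, the numbers $x_n:=u(\theta+n\alpha)-nl$ are the Pr\"ufer angles of a solution $\psi$ for $H_\theta$. By \eqref{eq:T2}, the norms $r(n):=\|(\psi(n+1),\psi(n))\|$ satisfy $r(n)=e^{-\varphi(\theta+n\alpha)/2}r(n-1)$. The Birkhoff averages of $\varphi$ converge uniformly to $\int_0^1\varphi<0$. So there are $c,C>0$, independent of $\theta$, with
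\begin{equation}\label{eq:growth}
r(m)\leq Ce^{-c(n-m)}r(n),\qquad m\leq n.
\end{equation}
The same estimate holds for the left limits in $\theta$. The transfer matrices therefore grow exponentially, uniformly on the hull. By Johnson's theorem \cite[Secs.~3.8 and~4.9]{DF}, this implies $E\notin\Sigma$. Moreover, $1-N(E)=\lim x_n/n=k\alpha-l$. Hence $E\in\Gamma_{-k}$.

Assume in addition that $f$ is continuous at $n\alpha$ for all $n\leq-2$. Then $u(n\alpha)-nl$ and $u((n\alpha)-)-nl$, $n\leq-2$, are Pr\"ufer angles for the same potential. By \eqref{eq:growth}, both solutions decay at $-\infty$, so they are proportional. Thus the jump $\Delta(n\alpha)$ of $u$ is an integer which does not depend on $n\leq-2$. These jumps are summable, so they vanish.

Put $x:=u(-2\alpha)$. By \eqref{eq:T1} and \eqref{eq:inv}, the inequalities $u(0-)\leq0\leq u(0)$ read
\[
T_{f((-\alpha)-)}(x)\leq-2l-\tfrac12\leq T_{f(-\alpha)}(x).
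\]
So $T_s(x)\in\Z+\frac12$ for some $s\in[f((-\alpha)-),f(-\alpha)]$. With the potential $s$ at the site $-1$, the solution which decays at $-\infty$ vanishes at the origin. In other words, $E$ is an eigenvalue of $H^-$ modified in this way.

This proves all the claims about $\Gamma_{-k}$. Indeed, a function with a single jump takes infinitely many values, and for it $s=f(-\alpha)$. In the Kohmoto model the discontinuities are $0$ and $-\alpha$ modulo $1$, and $s\in[0,V]$.

For $\Gamma_k$, apply the above to the same $f$ and the frequency $1-\alpha$. This reflects the lattice, so it exchanges $H^+$ with $H^-$ and $\Gamma_k$ with $\Gamma_{-k}$. The assumption of Lemma~\ref{lem:denjoy} is preserved. In both (b) and (c), $f$ is continuous at $n\alpha$ for all $n\geq1$. So no modification is needed, and $H^+$ has an eigenvalue in $\Gamma_k$.
\end{proof}

\begin{thebibliography}{BBL26b}

\bibitem[AFP00]{AFP} L.~Ambrosio, N.~Fusco and D.~Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

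\bibitem[AK06]{AK} A.~Avila and R.~Krikorian, \emph{Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles}, Ann. of Math. \textbf{164} (2006), 911--940.

\bibitem[BBL24]{BBL2} R.~Band, S.~Beckus and R.~Loewy, \emph{The dry ten Martini problem for Sturmian Hamiltonians}, arXiv:2402.16703.

\bibitem[BBL26]{BBL1} R.~Band, S.~Beckus and R.~Loewy, \emph{Complete hierarchical structure of the spectral bands in the Kohmoto model}, arXiv:2607.06361.

\bibitem[BBG92]{BBG} J.~Bellissard, A.~Bovier and J.-M.~Ghez, \emph{Gap labelling theorems for one dimensional discrete Schr\"odinger operators}, Rev. Math. Phys. \textbf{4} (1992), 1--37.

\bibitem[BIST89]{BIST} J.~Bellissard, B.~Iochum, E.~Scoppola and D.~Testard, \emph{Spectral properties of one dimensional quasi-crystals}, Comm. Math. Phys. \textbf{125} (1989), 527--543.

\bibitem[BS75]{BS} M.~Sh.~Birman and M.~Z.~Solomyak, \emph{Remarks on the spectral shift function}, J. Soviet Math. \textbf{3} (1975), 408--419.

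\bibitem[Cra83]{Cr} W.~Craig, \emph{Pure point spectrum for discrete almost periodic Schr\"odinger operators}, Comm. Math. Phys. \textbf{88} (1983), 113--131.

\bibitem[DF22]{DF} D.~Damanik and J.~Fillman, \emph{One-dimensional ergodic Schr\"odinger operators I. General theory}, American Mathematical Society, 2022.

\bibitem[DGL17]{DGL} D.~Damanik, M.~Goldstein and M.~Lukic, \emph{The isospectral torus of qu quasi-periodic Schr\"odinger operators via periodic approximations}, Invent. Math. \textbf{207} (2017), 895--980.

\bibitem[DK05]{DK} D.~Damanik and R.~Killip, \emph{Ergodic potentials with a discontinuous sampling function are non-deterministic}, Math. Res. Lett. \textbf{12} (2005), 187--192.

\bibitem[DKL00]{DKL} D.~Damanik, R.~Killip and D.~Lenz, \emph{Uniform spectral properties of one-dimensional quasicrystals, III. $\alpha$-continuity}, Comm. Math. Phys. \textbf{212} (2000), 191--204.

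\bibitem[DL06]{DL} D.~Damanik and D.~Lenz, \emph{Zero-measure Cantor spectrum for Schr\"odinger operators with low-complexity potentials}, J. Math. Pures Appl. \textbf{85} (2006), 671--686.

\bibitem[GS96]{GS} F.~Gesztesy and B.~Simon, \emph{The xi function}, Acta Math. \textbf{176} (1996), 49--71.

\bibitem[Her79]{He} M.~Herman, \emph{Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES \textbf{49} (1979), 5--233.

\bibitem[JK19]{JK} S.~Jitomirskaya and I.~Kachkovskiy, \emph{All couplings localization for quasiperiodic operators with monotone potentials}, J. Eur. Math. Soc. \textbf{21} (2019), 777--795.

\bibitem[JL99]{JL} S.~Jitomirskaya and Y.~Last, \emph{Power-law subordinacy and singular spectra I. Half-line operators}, Acta Math. \textbf{183} (1999), 171--189.

\bibitem[JS26]{JS} S.~Jitomirskaya and T.~Stoiber, \emph{Large gaps and the ten martini problem for monotone quasiperiodic Schr\"odinger operators}, arXiv:2611.21544.

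\bibitem[KPS25]{KPS} I.~Kachkovskiy, L.~Parnovski and R.~Shterenberg, \emph{On gaps in the spectra of quasiperiodic Schr\"odinger operators with discontinuous monotone potentials}, Int. Math. Res. Not. (2025), rnaf085; arXiv:2407.00705.

\bibitem[Lot02]{Lo} M.~Lothaire, \emph{Algebraic combinatorics on words}, Cambridge University Press, 2002.

\bibitem[PR09]{PR} A.~Poltoratski and C.~Remling, \emph{Reflectionless Herglotz functions and Jacobi matrices}, Comm. Math. Phys. \textbf{288} (2009), 1007--1021.

\bibitem[P\"os83]{Po} J.~P\"oschel, \emph{Examples of discrete Schr\"odinger operators with pure point spectrum}, Comm. Math. Phys. \textbf{88} (1983), 447--463.

\bibitem[Rem11]{Re} C.~Remling, \emph{The absolutely continuous spectrum of Jacobi matrices}, Ann. of Math. \textbf{174} (2011), 125--171.

\bibitem[SY97]{SY} M.~Sodin and P.~Yuditskii, \emph{Almost periodic Jacobi matrices with homogeneous spectrum, infinite dimensional Jacobi inversion, and Hardy spaces of character-automorphic functions}, J. Geom. Anal. \textbf{7} (1997), 387--435.

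\bibitem[Tes00]{Te} G.~Teschl, \emph{Jacobi operators and completely integrable nonlinear lattices}, American Mathematical Society, 2000.

\end{thebibliography}

\appendix
\renewcommand{\thesection}{\Roman{section}}

\section{Convergence in measure of Herglotz functions}\label{app:conv}

This appendix contains the lemma used in Step~2 of the proof of Proposition~\ref{prop:upper}. It is a form of the familiar fact that weak convergence of contractions to a unitary is strong.

\begin{lem}\label{lem:conv}
Let $W_j$ and $W$ be holomorphic on $\C_+$, with values in the $2\times2$ matrices of non-negative imaginary part. Suppose that $W_j\to W$ pointwise and that $W(E+i0)$ is Hermitian for almost every $E$. Then $W_j(\cdot+i0)\to W(\cdot+i0)$ in measure on bounded subsets of $\R$.
\end{lem}

\begin{proof}
The Cayley transforms $K_j:=(W_j-i)(W_j+i)^{-1}$ and $K:=(W-i)(W+i)^{-1}$ are contractions, so they are the Poisson integrals of their boundary values. The Poisson kernels span a dense subspace of $L^1(\R)$. Hence the boundary values of $K_j$ converge to those of $K$ in the weak-$*$ topology of $L^\infty(\R)$. The boundary values of $K$ are unitary. With $d\tau:=\frac{dE}{\pi(1+E^2)}$ and the Hilbert--Schmidt norm, we obtain
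\[
\int\|K_j-K\|_{\mathrm{HS}}^2\,d\tau\leq4-2\operatorname{Re}\int\tr(K^*K_j)\,d\tau\longrightarrow0 .
\]
So $K_j\to K$ in $\tau$-measure. The matrix $1-K=2i(W+i)^{-1}$ is invertible almost everywhere on $\R$. The claim now follows from $W_j=i(1+K_j)(1-K_j)^{-1}$.
\end{proof}

\end{document}
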